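\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\W{{\mathcal W}}
\def\e{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}
\title[Melnikov functions of arbitrary order]{Differential power series and Melnikov functions of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first non-vanishing Melnikov function of a polynomial perturbation of a plane polynomial Hamiltonian system is an iterated integral whose length is bounded in terms of the unperturbed system alone, whatever the order $k$ of this function and the degree $m$ of the perturbation. We deduce that on a period annulus it has at most $Ckm$ zeros, where $C$ depends only on the Hamiltonian. Both results rest on an inequality of Artin--Rees type for differential power series.
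\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $H\in\C[x,y]$, let $\gamma(t)\subset\Gamma_t=\{H=t\}$ be a continuous family of loops, and let $\omega_1,\omega_2,\dots$ be polynomial one-forms. The holonomy along $\gamma$ of the foliation
\begin{equation}\label{fol}
dH+\e\omega_1+\e^2\omega_2+\dots=0,
\end{equation}
unless it is the identity, has an expansion
\begin{equation}\label{ret}
P_\gamma(t)=t+\e^kM_k(t)+O(\e^{k+1}),\qquad M_k\not\equiv0 .
\end{equation}
We call $M_k$ the \emph{principal Melnikov function} and $k$ its order. This paper answers three related questions.

\begin{description}
\item[(a)] Let $S$ be an infinite set of differential power series, evaluated at functions which are $O(\e)$. Can a series of very high order give the dominant value? In Section \ref{s2} we show that it cannot, uniformly in the functions (Theorem \ref{main}).

\item[(b)] The function $M_k$ is a combination of iterated integrals of length at most $k$. Is there a bound for this length which does not depend on the perturbation? In Section \ref{s3} we prove that there is one, for every $H$ and $\gamma$. The order of the Fuchsian equation satisfied by $M_k$ is bounded as well, and all principal Melnikov functions lie in one finite-dimensional vector space over $\C(t)$ (Theorem \ref{length}). For real ovals, the bounds for the length and for the order of the equation depend only on $\deg H$ (Corollary \ref{ovals}).

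\item[(c)] How many zeros can $M_k$ have on a period annulus, if the $\omega_j$ are of degree at most $m$? In Section \ref{s4} we obtain the bound $Ckm$, where $C$ depends only on $H$ (Theorem \ref{zeros}).
\end{description}

The coefficient of $\e$ in $P_\gamma$ is the Abelian integral $-\int_{\gamma(t)}\omega_1$. Gavrilov and Pakovich \cite{GP} determined when it vanishes identically for hyperelliptic $H$. As they point out, the center problem, and with it the count of limit cycles, then passes to the higher terms of the expansion. Questions {\bf(b)} and {\bf(c)} concern these terms.

Question {\bf(b)} goes back to Gavrilov and Iliev \cite{GI}. For generic $H$ the function $M_k$ is always an Abelian integral, by the algorithm of Fran\c coise \cite{Fr}, but for special $H$ it need not be \cite{GI}. Gavrilov \cite{G05} proved that it is an iterated integral of length at most $k$ and satisfies a Fuchsian equation. Marde\v si\'c, Novikov, Ortiz-Bobadilla and Pontigo-Herrera \cite{M1} bounded the length by a topological invariant of $(H,\gamma)$, the orbit depth, and conjectured that this bound is optimal. They then found that the depth is infinite for a cycle of $H=(x^2-1)(y^2-1)$ \cite{M2}, so that their conjecture predicts unbounded length. Theorem \ref{length} disproves this conjecture.

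The closest earlier work known to us is \cite{M3}, by the same authors. They show that the vanishing of sufficiently many Melnikov functions lowers the bound $k$ for the length by any prescribed number. From \cite{M3} we take the idea of treating holonomies as differential polynomials and applying the Ritt--Raudenbush theorem. Note that when the degree $m$ is fixed, the length is bounded simply because the Bautin ideal is finitely generated (cf.\ \cite{G08}). The difficulty is to obtain a bound independent of $m$.

For $k=1$, question {\bf(c)} is the infinitesimal 16th Hilbert problem \cite{BNY}. A bound linear in $m$ is then due to Petrov and Khovanskii, and was made uniform by Binyamini and Dor \cite{BD}. For arbitrary $k$, a bound of order $km$ was known for special Hamiltonians, such as the harmonic oscillator \cite{Il}. The general bound of Benditkis and Novikov \cite{BN} is explicit and uniform in $H$, but grows faster than exponentially with $k$. Our constants are not effective, and we give no bound for $k$ itself.

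The key to {\bf(b)} and {\bf(c)} is {\bf(a)}. The Ritt--Raudenbush theorem controls the exact solutions of a system of polynomial differential equations. A principal Melnikov function is instead the leading term of the \emph{error} in an infinite system of equations, and these equations have infinite order. We control the error by making the system principal along a sequence of approximate solutions. The procedure adapts Zariski's local uniformization \cite{Z} and Hironaka's maximal contact. The Newton polygon step and the differential Hensel lemma which it uses are familiar from valued differential algebra \cite{Sc,ADH}.

\section{Orders of vanishing of differential power series}\label{s2}

Let $K$ be a differential field of characteristic zero. Extend its derivation to $K[[\e]]$ coefficientwise, and denote by $v$ the order in $\e$. Then $v(y')\ge v(y)$.

For a domain $B$ and a finite or countable set of variables $V$, we denote by $B[[V]]$ the ring of formal sums $F_0+F_1+\cdots$, where $F_d$ is a homogeneous \emph{polynomial} of degree $d$. The least $d$ with $F_d\ne0$ is denoted by $\ord F$, and the constant term by $\bar F$. We have $\ord FG=\ord F+\ord G$.

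A \emph{differential power series} in $r$ unknowns is an element $F$ of the ring $\Q[[Y_{ij}:1\le i\le r,\ j\ge0]]$. For $y_1,\dots,y_r\in\e K[[\e]]$, its value $F(y)\in K[[\e]]$ is obtained by substituting $y_i^{(j)}$ for $Y_{ij}$.

\begin{theorem}\label{main}
For every non-empty set $S$ of differential power series in $r$ unknowns there is an integer $\ell\ge1$ such that
\begin{equation}\label{AR}
v(F(y))\ \ge\ \min_{G\in S}v(G(y))+\ord F-\ell
\end{equation}
for all $F\in S$ and all $y\in(\e K[[\e]])^r$.
\end{theorem}

The proof occupies the rest of this section. After enlarging $K$, we may suppose that every equation $Lc=b$, where $b\in K$ and $L$ is a non-zero linear differential operator over $K$, has a solution $c\in K$.

\subsection{Charts}
Fix a non-principal ultrafilter on the positive integers. The words ``for almost all $n$'' will mean ``for all $n$ in some member of the ultrafilter''. Let $\K$ be the corresponding ultrapower of $K$. It is a differential field. By a \emph{coefficient ring} we mean a $\Q$-subalgebra $B\subset\K$ generated by finitely many elements and their derivatives.

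The Ritt--Raudenbush theorem \cite[Ch.~VII]{Ka} states that every radical differential ideal in a ring of differential polynomials over $\Q$ in finitely many unknowns is the radical of a finitely generated differential ideal. Apply it to the ideal of relations between the generators of $B$, and represent these generators by sequences in $K$. For almost all $n$, the $n$th terms satisfy the finitely many basic relations, and hence all relations. We obtain, for almost all $n$, differential homomorphisms
$$e_n:B\to K$$
such that the sequence $e_n(b)$ represents $b$, for each $b\in B$. If $B\subset B'$, the homomorphisms constructed for the two rings agree on $B$ for almost all $n$.

\begin{definition}
A chart is a ring $A=B[[V]]$, where $B$ is a coefficient ring, together with values $e_n(Z)\in\e K[[\e]]$ and a series $\partial Z\in A$ of positive order for each $Z\in V$. We require that, for almost all $n$, the equality $e_n(\partial Z)=e_n(Z)'$ hold for all $Z\in V$ simultaneously.
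\end{definition}

Thus, for almost all $n$, we have homomorphisms $e_n:A\to K[[\e]]$, and
\begin{equation}\label{vord}
v(e_nF)\ge\ord F\qquad\text{for all }F\in A.
\end{equation}
By the Leibniz rule, $\partial$ and the derivation of $B$ extend to a derivation of $A$, which commutes with the $e_n$ and does not lower the order. We write $v(F)$ for the class of the sequence $v(e_nF)$, which is either $\infty$ or an element of the ordered ultrapower of $\Z$. Observe that $\bar F=0$ if and only if $v(F)>0$.

A \emph{morphism} of charts $B[[V]]\to B'[[V']]$, where $B\subset B'$, is a substitution $\varphi$ of series of positive order for the variables $V$, such that $e_n\circ\varphi=e_n$ for almost all $n$. It is not required to commute with $\partial$. It preserves constant terms and does not lower the order. We usually denote an element and its image by the same letter.

We shall use two constructions.
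\begin{itemize}
\item An \emph{enlargement} of a chart consists in adjoining finitely many elements of $\K$ to $B$, and finitely many \emph{monomial variables} to $V$. These are variables $U$ with $\partial U=0$ and $e_n(U)=\e^{a_n}$, $a_n\ge1$. Any given $F$ with $\bar F\ne0$ becomes a unit after an enlargement.
\item An \emph{extension of order} $s\in\{0,1,\dots,\infty\}$ of $A=B[[V]]$ is a chart
$$A[[Y]]=B[[V\cup\{Y_j:0\le j<s\}]]$$
which induces the given structure on $A$, and in which $\partial Y_j=Y_{j+1}$ for $j+1<s$. So $e_n(Y_j)=y_n^{(j)}$ for a sequence $y_n\in\e K[[\e]]$. If $s=\infty$, this sequence is arbitrary. If $s$ is finite, $y_n^{(s)}$ must be the value of a series from $A[[Y]]$. An extension of order $0$ is $A$ itself.
\end{itemize}
If $A\to A'$ is a morphism, then the same sequence $y_n$ defines an extension $A'[[Y]]$ of order $s$, and a morphism $A[[Y]]\to A'[[Y]]$. We call this \emph{base change}.

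\begin{definition}
A morphism principalizes a non-empty subset $S$ of a chart if the image of some element of $S$ divides the images of all the others. A class $\W$ of charts is good if it is closed under enlargements, and every non-empty subset of a chart from $\W$ is principalized by a morphism to a chart from $\W$.
\end{definition}

Clearly, a union of good classes is good.

\begin{lemma}\label{mono}
The class of charts having finitely many variables, all of them monomial, is good.
\end{lemma}

\begin{proof}
We use the following form of Perron's algorithm \cite{Z,El}: finitely many positive elements of a totally ordered abelian group are combinations, with non-negative integer coefficients, of positive elements which are linearly independent over $\Z$.

Let $S\subset B[[U_1,\dots,U_p]]$. Applying this statement to the $v(U_i)$, and making the corresponding monomial substitution, we may suppose that the $v(U_i)$ are independent. Then distinct monomials have distinct values of $v$.

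If $S\ne\{0\}$, then by Dickson's lemma there are finitely many monomials $U^{\alpha_0},\dots,U^{\alpha_l}$ occurring in elements of $S$, such that every monomial occurring in an element of $S$ is divisible by one of them. Let $v(U^{\alpha_0})$ be the smallest value. Apply Perron's algorithm to the $v(U_i)$ and the differences $v(U^{\alpha_j})-v(U^{\alpha_0})$, $j\ge1$. In the new variables, all the monomials occurring in $S$, other than $U^{\alpha_0}$, become proper multiples of $U^{\alpha_0}$. After an enlargement, an element of $S$ in which $U^{\alpha_0}$ occurs is the product of $U^{\alpha_0}$ and a unit. It therefore divides all the others.
\end{proof}

\subsection{Adjunction of one function}
We first record a version of Hensel's lemma. For $G\in A[[Y]]$ and $y\in\e K[[\e]]$, we denote by $G_n(y)$ the result of applying $e_n$ to $A$ and substituting $y^{(j)}$ for $Y_j$.

\begin{lemma}\label{hensel}
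Let $A$ be a chart, and let $G\in A[[Y_0,Y_1,\dots]]$ have zero constant term. Suppose that some $Y_j$ occurs in the linear part of $G$, and let $s'$ be the largest such index. Let $y_n\in\e K[[\e]]$ be any sequence. Then there are an extension $D$ of order $s'$ of an enlargement of $A$, and an element $y^*\in D$ of positive order, such that for almost all $n$
$$v(y_n-e_n(y^*))\ge v(G_n(y_n)).$$
\end{lemma}

\begin{proof}
Enlarge $A$ so that the coefficient of $Y_{s'}$ in the linear part is invertible. For almost all $n$, the terms of the linear part which contain the $Y_j$ define a non-zero operator $L_n$ over $K$, and
$$G_n(y+\e^ic)=G_n(y)+\e^iL_nc+O(\e^{i+1}),\qquad i\ge1,\quad c\in K,\quad y\in\e K[[\e]].$$
Starting from $y_n$ and cancelling the leading terms one after another, we find $y_n^*$ with $G_n(y_n^*)=0$ and $v(y_n-y_n^*)\ge v(G_n(y_n))$.

Consider the extension of infinite order defined by the sequence $y_n^*$. The linear part of $\partial^iG$ contains $Y_{s'+i}$ with an invertible coefficient, and no $Y_j$ with larger index. Hence the linear parts of the variables of $A$, of $Y_0,\dots,Y_{s'-1}$, and of the $\partial^iG$, $i\ge0$, form a basis of the module of linear forms. Solving degree by degree, we can rewrite every series as a series in these elements.

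All the $\partial^iG$ have value zero. Consequently $Y_{s'}$ has the same values as some series of positive order in the variables of $A$ and $Y_0,\dots,Y_{s'-1}$. If $s'>0$, we take this series for $\partial Y_{s'-1}$, which defines $D$, and put $y^*=Y_0$. If $s'=0$, we take it for $y^*$.
\end{proof}

\begin{proposition}\label{step}
Let $1\le s\le\infty$, and let $\W$ be a good class closed under extensions of order less than $s$. Then the class $\W^+$, consisting of the charts from $\W$ and their extensions of order $s$, is good.
\end{proposition}

\begin{proof}
The class $\W^+$ is closed under enlargements by base change. Let $A\in\W$, let $A[[Y]]$ be an extension of order $s$ defined by a sequence $y_n$, and let $S\subset A[[Y]]$. Write
$$F=\sum_\lambda a_{F,\lambda}Y^\lambda,\qquad a_{F,\lambda}\in A,\quad F\in S.$$
Principalize the set of all the $a_{F,\lambda}$ and make the base change. If they all become zero, we are done. Otherwise they are all divisible by one of them, say $a\ne0$. Division by $a$ lowers all orders by the same number, so the quotients $F/a$ again belong to $A[[Y]]$, and it suffices to principalize them. We may therefore suppose that the number
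$$d=d(S)=\min\{|\lambda|:\ \bar a_{F,\lambda}\ne0\text{ for some }F\in S\}$$
is finite. We argue by induction on $d$. If $d=0$, then $S$ contains a unit after an enlargement.

Let $d\ge1$. Choose $F^0\in S$ and a monomial $Y^\mu=Y^\nu Y_j$ of degree $d$ such that $\bar a_{F^0,\mu}\ne0$, and put
$$G=\frac{\partial^{d-1}F^0}{\partial Y^\nu}.$$
Then $\bar G=0$, and $Y_j$ occurs in the linear part of $G$. Apply Lemma \ref{hensel}. Since $s'<s$, the resulting chart $D$ belongs to $\W$.

If $G_n(y_n)=0$ for almost all $n$, then $Y_j\mapsto\partial^jy^*$ is a morphism $A[[Y]]\to D$, and we are done because $\W$ is good. Otherwise, adjoin to $D$ a monomial variable $U$ with
\begin{equation}\label{U}
v(e_nU)=v(G_n(y_n)),
\end{equation}
and write
$$y_n=e_n(y^*)+e_n(U)(c_n+z_n),\qquad c_n\in K,\quad z_n\in\e K[[\e]].$$
Adjoin also the element $c\in\K$ represented by the sequence $c_n$. Below, $y^*$, $c$ and $z$ stand for the collections of derivatives of orders less than $s$ when they are used as arguments of a series.

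\emph{Division by the dominant coefficient.} Taylor's formula gives
$$F(y^*+UT)=\sum_\lambda F_\lambda U^{|\lambda|}T^\lambda,\qquad F_\lambda\in D,\quad \bar F_\lambda=\bar a_{F,\lambda},$$
where for each $F$ the order of $F_\lambda U^{|\lambda|}$ tends to infinity with $\lambda$. Principalize the set of all the $F_\lambda U^{|\lambda|}$ by a morphism $D\to D'$, $D'\in\W$. We obtain
\begin{equation}\label{div}
F(y^*+UT)=b\,\widetilde F(T),\qquad \widetilde F(T)=\sum_\lambda b_{F,\lambda}T^\lambda,
\end{equation}
where one of the $b_{F,\lambda}$ equals $1$. Since $b$ divides $F^0_\mu U^d$, we have
\begin{equation}\label{vb}
v(b)\le d\,v(U).
\end{equation}
In particular $b\ne0$, so the order of $b_{F,\lambda}$ also tends to infinity with $\lambda$. Hence $\widetilde F(c+Z)$ is a well-defined element of $D'[[Z]]$, where $Z=(Z_j)_{j<s}$.

\emph{The sequence $z_n$ defines an extension of order $s$.} This needs proof only for finite $s$. Let $\Phi=\partial Y_{s-1}$. In $D'[[Z]]$ we can write
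$$\Phi\big(y^*+U(c+Z)\big)-\partial^sy^*=\varrho+U\Psi(Z),\qquad\varrho\in D'.$$
For $Z=z_n$, the value of the left-hand side is $e_n(U)(c_n+z_n)^{(s)}$. Therefore $v(\varrho)\ge v(U)$.

Principalize the pair $\{\varrho,U\}$. If $\varrho$ divides $U$, the quotient has $v=0$ and becomes a unit after an enlargement. So in either case we may suppose that $U$ divides $\varrho$. Now $z_n^{(s)}$ is the value of the series $\varrho/U+\Psi(Z)-c^{(s)}$. Its constant term is zero because $v(z_n^{(s)})>0$. Thus $D'[[Z]]$ is an extension of order $s$.

The substitution $Y\mapsto y^*+U(c+Z)$ is a morphism $A[[Y]]\to D'[[Z]]$ which takes $F$ to $b\widetilde F(c+Z)$. It remains to show that the set $\widetilde S=\{\widetilde F(c+Z):F\in S\}$ satisfies $d(\widetilde S)<d$.

\emph{The number $d$ decreases.} Consider the polynomials
$$p_F(T)=\sum_\lambda\bar b_{F,\lambda}T^\lambda\in\K[T].$$
They are not all zero, and $d(\widetilde S)$ is the least of their multiplicities at the point $c$. By \eqref{vb} there are two cases.

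If $v(b)<d\,v(U)$, then $v(b_{F,\lambda})>0$ whenever $|\lambda|\ge d$. All the $p_F$ then have degree less than $d$, and so $d(\widetilde S)<d$.

If $v(b)=d\,v(U)$, differentiate \eqref{div}:
$$b\,\frac{\partial^{d-1}\widetilde F^0}{\partial T^\nu}=U^{d-1}G(y^*+UT).$$
Evaluate at $T=c_n+z_n$. By \eqref{U}, the right-hand side has valuation exactly $d\,v(U)$. Hence the derivative $\partial^{d-1}p_{F^0}/\partial T^\nu$ does not vanish at $c$, and again $d(\widetilde S)<d$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For a class $\W$, let $\W(s)$ be the class of charts obtained from those of $\W$ by finitely many extensions of order at most $s$. We claim that $\W(s)$ is good for every good $\W$ and every $s\le\infty$.

This is trivial for $s=0$. Suppose it is known for all $s'<s$ and all good classes. Then $\W^-=\bigcup_{s'<s}\W(s')$ is good and closed under extensions of order less than $s$. By Proposition \ref{step}, the operation $\W\mapsto(\W^-)^+$ takes good classes to good classes. Since $\W(s)$ is the union of the iterates of $\W$ under this operation, the claim follows.

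Suppose now that Theorem \ref{main} is false. Then for every $n$ there are $F^n\in S$ and $y_n\in(\e K[[\e]])^r$ such that
\begin{equation}\label{bad}
v(F^n(y_n))<\min_{G\in S}v(G(y_n))+\ord F^n-n .
\end{equation}
The sequence $y_n$ makes $\Q[[Y_{ij}]]$ a chart, obtained from the chart $\Q$ by $r$ extensions of infinite order. By Lemma \ref{mono} and the claim, there are a morphism $\varphi$ and an element $G\in S$ such that $\varphi(F)=\varphi(G)b_F$ for all $F\in S$.

If $\varphi(G)=0$, then for almost all $n$ all elements of $S$ vanish at $y_n$, contrary to \eqref{bad}. Otherwise put $\ell=\ord\varphi(G)$. Then $\ord b_F\ge\ord F-\ell$. By \eqref{vord}, for almost all $n$ we have
$$v(F(y_n))\ge v(G(y_n))+\ord F-\ell\qquad\text{for all }F\in S.$$
This contradicts \eqref{bad} for $n\ge\ell$. \qed

\section{The length of Melnikov functions}\label{s3}

Let $\Sigma\subset\C$ be a finite set, containing the critical values of $H$, outside of which $H$ is a locally trivial fibration. To simplify the notation we suppose that the fibers are connected. Otherwise $H=g(\widetilde H)$, where $g$ is a polynomial and $\widetilde H$ has connected generic fibers. One then replaces $H$ by $\widetilde H$ and $\omega_j$ by $\omega_j/g'(\widetilde H)$, and adds the zeros of $g'$ to $\Sigma$. The proofs below are not affected by this fixed denominator.

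The series \eqref{fol} may be formal in $\e$, since the coefficient of $\e^j$ in a holonomy map depends only on $\omega_1,\dots,\omega_j$.

\subsection{Holonomy and the orbit of a loop}
Fix $t_0\notin\Sigma$ and a base point $p_0\in\gamma(t_0)$. The group $\Pi=\pi_1(\Gamma_{t_0},p_0)$ is free, with generators $x_1,\dots,x_r$. Let $\Pi_1=\Pi$, $\Pi_{j+1}=[\Pi,\Pi_j]$ be its lower central series. The monodromy of $H$ acts on $\Pi$ by outer automorphisms. Let $N$ be the normal subgroup generated by the orbit of $\gamma(t_0)$.

On a transversal at $p_0$, parameterized by $H$, each $w\in\Pi$ has a holonomy map $P_w(t)=t+O(\e)$. The following observation is from \cite{GI}.

\begin{lemma}\label{gi}
If $P_\gamma=t+O(\e^k)$, then
$$P_w=t+\e^kM_w(t)+O(\e^{k+1})\qquad\text{for all }w\in N.$$
The map $w\mapsto M_w$ is additive, vanishes on $[N,\Pi]$, and does not depend on the transversal. The analytic continuation of $M_w$ along a path in $\C\setminus\Sigma$ is the function attached to the continuation of $w$.
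\end{lemma}

\begin{proof}
A change of the base point or of the transversal, or a conjugation in $\Pi$, conjugates $P_w$ by a map $t+O(\e)$. This does not change the first non-zero term of $P_w-t$. The vanishing of the coefficients of $\e,\dots,\e^{k-1}$ persists when the loop and the transversal are moved continuously, by the identity theorem. Finally, the coefficients of $\e^k$ add under composition.
\end{proof}

\begin{theorem}\label{depth}
There is an integer $\ell$, depending only on the pair $(\Pi,N)$, such that for every perturbation \eqref{fol} with $P_\gamma=t+O(\e^k)$ we have
$$P_w=t+O(\e^{k+j-\ell})\qquad\text{for all }w\in N\cap\Pi_j.$$
In particular, $M_w\equiv0$ for $w\in N\cap\Pi_{\ell+1}$.
\end{theorem}

\begin{proof}
Let $K$ be the field of germs of meromorphic functions at $t_0$. Up to isomorphism it does not depend on $t_0$. Substitution of $P_w$ for $t$ is an automorphism of $K[[\e]]$ which is the identity modulo $\e$. Its logarithm is a derivation $f_w\,d/dt$ with $f_w\in\e K[[\e]]$, and $f_w$ has the same leading term as $P_w-t$. These automorphisms form a representation of $\Pi$.

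Write $w$ as a word in the $x_i$. By the Campbell--Hausdorff formula,
$$\log w(e^{X_1},\dots,e^{X_r})$$
is a Lie series with rational coefficients. It has no terms of degree less than $j$ if $w\in\Pi_j$. Substitute $X_i=y_i\,d/dt$, and use the rule
$$[f\,d/dt,\ g\,d/dt]=(fg'-f'g)\,d/dt.$$
We obtain a differential power series $F_w$, depending only on the word $w$, such that
$$f_w=F_w(f_{x_1},\dots,f_{x_r}),\qquad \ord F_w\ge j\ \text{ for }w\in\Pi_j .$$
By Lemma \ref{gi}, $v(f_w)\ge k$ for all $w\in N$. It remains to apply Theorem \ref{main} to the set $S=\{F_w:w\in N\}$.
\end{proof}

Thus $w\mapsto M_w$ is a linear function on the space
$$E=\Big(N\big/[N,\Pi](N\cap\Pi_{\ell+1})\Big)\otimes\C,$$
on which the monodromy acts. The images of the subgroups $N\cap\Pi_j$ define an invariant filtration of $E$. Its graded pieces are subquotients of
$$(\Pi_j/\Pi_{j+1})\otimes\C\subset H_1(\Gamma_{t_0},\C)^{\otimes j},\qquad j\le\ell.$$
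Hence
$$q=\dim E\le r+r^2+\dots+r^\ell .$$
Moreover, by the monodromy theorem for $H_1(\Gamma_t)$, all eigenvalues of the local monodromies of $E$ at the points of $\Sigma\cup\{\infty\}$ are roots of unity.

\subsection{Growth of Melnikov functions}
Let $\Omega\ni t_0$ be the plane slit along disjoint rays issuing from the points of $\Sigma$. For a given perturbation, let $m\ge1$ be a bound for the degrees of $\omega_1,\dots,\omega_k$.

\begin{lemma}\label{growth}
For every $w\in N$ there is a semialgebraic function $u\ge2$ on $\Omega$, independent of the perturbation, such that
$$|M_w(t)|\le C'\,u(t)^{km},\qquad t\in\Omega .$$
The constant $C'$ may depend on the perturbation.
\end{lemma}

\begin{proof}
We may suppose that $\omega_j=0$ for $j>k$. By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, $\Omega$ is a finite union of connected semialgebraic sets over each of which $H$ is semialgebraically trivial. So the continuation of $w$ is represented by a semialgebraic family of loops $w(t)$, $t\in\Omega$. Put
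$$u_0(t)=2+\max_{z\in w(t)}\big(|z|+|\nabla H(z)|^{-1}\big).$$
Below, $a$ is a large integer depending only on $H$ and on this family. By the Cauchy--Crofton formula, the length of $w(t)$ is at most $u_0^a$.

Let $\tau$ be the arc length on $w(t)$. Through each point of the loop draw the complex line with direction $\overline{\nabla H}$. By the inverse function theorem, for $|h|\le u_0^{-a}$ there is a point $\Psi(\tau,h)$ on this line with $H(\Psi)=t+h$, depending holomorphically on $h$ and with $\Psi(\tau,0)$ on the loop. After increasing $a$, the quantities $|\Psi|$, $|\Psi_\tau|$ and $|\Psi_h|$ are at most $u_0^a$ on this domain.

With $\omega=\sum\e^j\omega_j$, the lifts of the loop to the leaves of \eqref{fol} are the solutions of
$$\frac{dh}{d\tau}=-\frac{\omega(\Psi_\tau)}{1+\omega(\Psi_h)} .$$
For $|\e|\le1$, both $|\omega(\Psi_\tau)|$ and $|\omega(\Psi_h)|$ are $O(|\e|u_0^{am+a})$. Hence there is $c>0$, independent of $t$, such that for $|\e|\le c\,u_0^{-4am}$ the solution with $h(0)=0$ stays in the disc $|h|\le u_0^{-a}$ along the whole loop. Its final value is $P_w(t)-t$. Cauchy's inequality in $\e$ gives the lemma, with $u=u_0^{4a}$.
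\end{proof}

\begin{theorem}\label{length}
Let $\ell$ and $q$ be as above. There are a constant $C$ and multivalued functions $I_1,\dots,I_q$, depending only on $H$ and $\gamma$, such that the principal Melnikov function of every perturbation \eqref{fol} has the following properties.
\begin{enumerate}
\item[(i)] $M_k=R_1I_1+\dots+R_qI_q$, where the $R_i$ are rational functions of degree at most $Ckm$, with poles in $\Sigma\cup\{\infty\}$.
\item[(ii)] $M_k$ satisfies a Fuchsian equation of order at most $q$.
\item[(iii)] $M_k$ is a linear combination, with coefficients algebraic in $t$, of iterated integrals of length at most $\ell$ of polynomial one-forms along $\gamma(t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $w_1,\dots,w_q\in N$ whose classes form a basis of $E$. Continuation along a closed path $\sigma$ multiplies the row $\mathbf M=(M_{w_1},\dots,M_{w_q})$ on the right by a matrix $T_\sigma$, which does not depend on the perturbation.

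By the solution of the Riemann--Hilbert problem in the class of regular systems \cite{De}, there is a multivalued matrix function $X$, holomorphic and invertible on $\C\setminus\Sigma$, with monodromy $X\mapsto XT_\sigma$. Both $X$ and $X^{-1}$ have moderate growth at $\Sigma\cup\{\infty\}$. The row
$$R=\mathbf MX^{-1}$$
is single-valued and holomorphic on $\C\setminus\Sigma$.

A semialgebraic function $u$ satisfies a non-trivial algebraic equation. Hence $u\le\phi_1/|\phi_2|$ for some non-zero polynomials $\phi_1,\phi_2$ in $\re t$ and $\im t$. On the circle $|t-c|=\varrho$, $c\in\Sigma$, the function $\phi_2$ is a trigonometric polynomial whose coefficients are polynomials in $\varrho$. The mean of $\log|\phi_2|$ on this circle differs by $O(1)$ from the logarithm of the modulus of the largest coefficient. It follows that the mean of $\log u$ is $O(|\log\varrho|)$ as $\varrho\to0$.

By Lemma \ref{growth}, the mean of $\log^+|R_i|$ on the circle is therefore at most
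$$Ckm|\log\varrho|+O(1),$$
where $C$ is independent of the perturbation. Since $\log^+|R_i|$ is subharmonic, the same estimate holds pointwise, with a larger $C$. So $R_i$ has at most a pole of order $Ckm$ at $c$. The same argument applies at infinity.

If $\mathbf c$ is the column of coordinates of $\gamma$ in $E$, then $M_k=RX\mathbf c$. This proves (i), with $(I_1,\dots,I_q)^T=X\mathbf c$. The continuations of $M_k$ have moderate growth and span a space of dimension at most $q$, which proves (ii).

To prove (iii), we may choose $p_0$ on a line $s\mapsto p(s)$ transversal to $\Gamma_{t_0}$. Take $p(s)$ as the base point on the fiber over $t(s)=H(p(s))$. Choose polynomial one-forms $\eta_1,\dots,\eta_r$ which give a basis of $H^1(\Gamma_{t_0},\C)$, and consider the truncated series
$$\log\Big(1+\sum_{j\ge1}\ \sum_{i_1,\dots,i_j}X_{i_1}\cdots X_{i_j}\int_w\eta_{i_1}\cdots\eta_{i_j}\Big)\pmod{\text{degree}>\ell}.$$
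By the shuffle relations, its coefficients $J_i(w,s)$ are linear combinations of iterated integrals of length at most $\ell$.

By Chen's theorem \cite{Ch}, this series identifies the complex Malcev Lie algebra of $\Pi/\Pi_{\ell+1}$ with the free nilpotent Lie algebra of class $\ell$. An additive function on a subgroup of $\Pi/\Pi_{\ell+1}$ is thus a linear function of the $J_i$. By Theorem \ref{depth} we get
$$M_w(t(s))=\sum_iA_i(s)J_i(w,s)\qquad\text{for all }w\in N.$$
Here we retain only a subset of the $J_i$ which, for generic $s$, is a basis of their span as functions on $N$.

The $A_i$ are then unique, and are given by Cramer's rule. They are single-valued, because the monodromy preserves $N$. Iterated integrals have moderate growth, and their continuations span finite-dimensional spaces (see \cite{G05}). By (ii), the same is true of the determinants in Cramer's rule. A single-valued quotient of two such functions is rational. So the $A_i$ are rational in $s$, and hence algebraic in $t$.
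\end{proof}

The orbit depth of \cite{M1} measures how far along the lower central series $N$ differs from $[N,\Pi]$. The example of \cite{M2} shows that this can continue indefinitely. So Theorem \ref{depth} is not a property of the groups alone: it depends on the holonomy being one-dimensional.

\subsection{Melnikov functions along ovals}

\begin{corollary}\label{ovals}
If $H$ is real and $\gamma(t)$ is a family of ovals, then $\ell$ and $q$ are bounded in terms of $\deg H$.
\end{corollary}

\begin{proof}
It suffices to show that only finitely many pairs $(\Pi,N)$ occur, up to isomorphism. We use generic topological triviality \cite[Corollaire 5.1]{Ve} and induction on the dimension. They show that the space of polynomials of a given degree is a finite union of locally closed subvarieties $T$ with the following property. There is a subvariety $\Sigma_T\subset T\times\C$, finite and unramified over $T$, such that the curves $\{H=t\}$ are smooth and form a locally trivial fibration over $(T\times\C)\setminus\Sigma_T$.

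This base is itself a locally trivial fibration over $T$. Therefore the pair $(\Pi,N)$ does not change when $(H,t)$ moves in the base and the loop varies continuously. By Hardt's theorem, the ovals lying over the real points of the base form finitely many continuous families.
\end{proof}

\section{Zeros of Melnikov functions}\label{s4}

In view of Theorem \ref{length}(i), we have to count the zeros of a function $pX\mathbf c$. Here $X$ is a fixed fundamental matrix of a linear system $X'=\mathcal AX$ with rational coefficients, $p$ is a row of polynomials of degree at most $D\ge1$, and $\mathbf c$ is a constant column. Estimates linear in $D$ are known for such functions under various hypotheses, see \cite{BD}. We give a direct proof of the one we need. Zeros are counted with multiplicities, and the constants $C$ are independent of $p$, $\mathbf c$ and $D$.

\subsection{Reduction to Wronskians}
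Let $g_1,\dots,g_\rho$ be linearly independent real analytic functions on an interval, and let $W_j=W(g_1,\dots,g_j)$ be their Wronskians, with $W_0=1$. We use a standard form of Rolle's theorem (cf.\ \cite{VP}): for every non-zero real linear combination $g$ of the $g_i$, the numbers of zeros satisfy
\begin{equation}\label{rolle}
Z(g)\le\rho+3\sum_{j=1}^\rho Z(W_j).
\end{equation}
Indeed, the functions $V_j=W(g_1,\dots,g_j,g)$ satisfy $(V_{j-1}/W_j)'=V_jW_{j-1}/W_j^2$. Hence
$$Z(V_{j-1})\le Z(V_j)+Z(W_{j-1})+2Z(W_j)+1$$
as long as $V_j\not\equiv0$. At the first $j$ with $V_j\equiv0$, the function $V_{j-1}$ is a constant multiple of $W_j$.

To bound the real part of $pX\mathbf c$ on a real interval, we may suppose that $X$, $p$ and $\mathbf c$ are real there. For this we replace them by
$$\begin{pmatrix}\re X&-\im X\\ \im X&\re X\end{pmatrix},\qquad(\re p,\,-\im p),\qquad\begin{pmatrix}\re\mathbf c\\ \im\mathbf c\end{pmatrix}.$$
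The new matrix is conjugate to the direct sum of $X(t)$ and $\overline{X(\bar t)}$, so it again solves a system with rational coefficients.

Put $f=pX$, and let $\rho$ be the dimension of the space $\mathcal E$ spanned by the entries of $f$. If $\chi$ is the common denominator of the entries of $\mathcal A$, then for $j\le\rho$
\begin{equation}\label{wedge}
f\wedge f'\wedge\dots\wedge f^{(j-1)}=Q_j\cdot\chi^{-j(j-1)/2}\Lambda^jX,
\end{equation}
where $Q_j$ is a non-zero row of polynomials of degree at most $CD$.

\begin{lemma}\label{arc}
On a compact segment or circular arc $J$ containing no pole of $\mathcal A$, the function $\re(pX\mathbf c)$ either vanishes identically or has at most $CD$ zeros.
\end{lemma}

\begin{proof}
Subdivide $J$, make M\"obius changes of the variable, and clear the denominators in $p$ by a positive factor. We may then suppose that $J=[-1,1]$, that the data are real, and that $X$ is holomorphic and invertible and $\chi\ne0$ on the disc $\Delta=\{|t|\le5\}$.

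In each $Q_j$ choose an entry with the largest maximum modulus on $\Delta$, and normalize this maximum to $1$. For a polynomial, the logarithms of its Mahler measure and of its maxima on $J$ and on $\Delta$ differ by at most a constant times its degree. Since the Mahler measure is multiplicative, the product of the chosen entries has modulus at least $e^{-CD}$ at some $t_1\in J$. The same is then true of each factor. By \eqref{wedge},
\begin{equation}\label{dbl}
\max_\Delta\|f\wedge\dots\wedge f^{(j-1)}\|\le e^{CD}\|(f\wedge\dots\wedge f^{(j-1)})(t_1)\|,\qquad j\le\rho .
\end{equation}

Choose a real orthogonal matrix $O$ such that, for each $j\le\rho$, only the first $j$ entries of $f^{(j-1)}(t_1)O$ can be non-zero. Let $g_1,\dots,g_\rho$ be the first $\rho$ entries of $fO$. Then $|W_j|\le\|f\wedge\dots\wedge f^{(j-1)}\|$ on $\Delta$, with equality at $t_1$. In particular the $g_i$ form a basis of $\mathcal E$. By \eqref{dbl} and Jensen's formula, each $W_j$ has at most $CD$ zeros on $J$. It remains to apply \eqref{rolle}.
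\end{proof}

\begin{lemma}\label{end}
Suppose that $t=0$ is a regular singular point of the system, and that the eigenvalues of its local monodromy have modulus one. There is $\delta>0$, depending only on $X$, such that $pX\mathbf c$, unless it vanishes identically, has at most $CD$ zeros on $(0,\delta)$. If it extends holomorphically to $t=0$, its order there is at most $CD$.
\end{lemma}

\begin{proof}
Taking the real or the imaginary part, we may suppose that the data are real. The hypotheses are preserved. Choose $\delta$ so that there is no other singular point in $|t|\le\delta$.

The local monodromy $T$ acts on $\mathcal E$. Complex conjugation reverses the loop, so $\bar T=T^{-1}$. Since the eigenvalues have modulus one, each eigenspace is invariant under conjugation, and therefore contains a real vector. Passing to quotients, we find a real basis $g_1,\dots,g_\rho$ of $\mathcal E$ in which $T$ is triangular. For this basis
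$$W_j=t^{\alpha_j}h_j(t),\qquad0\le\alpha_j<1,$$
where $h_j$ is single-valued and holomorphic in $0<|t|\le\delta$, with at most a pole of order $C$ at the origin.

By \eqref{wedge}, $W_j$ is a function of the form treated in Lemma \ref{arc}, for the fixed matrix $\chi^{-j(j-1)/2}\Lambda^jX$. So one of $\re W_j$, $\im W_j$ has at most $CD$ zeros on the circle $|t|=\delta$. Between two consecutive zeros of this function, the argument of $W_j$ changes by at most $\pi$. Apply the argument principle, going around any zeros on the circle by small arcs inside the disc. It shows that $h_j$ has at most $CD$ zeros in $|t|<\delta$, the origin included. Now \eqref{rolle} gives the first assertion.

If $g\in\mathcal E$ is holomorphic at the origin and vanishes there to order $\nu$, complete it to a basis of $\mathcal E$ by entries of $f$. This shows that $W_\rho=O(t^{\nu-C})$ as $t\to+0$. Hence $\nu\le CD$.
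\end{proof}

\subsection{Limit cycles bifurcating from a period annulus}

\begin{theorem}\label{zeros}
For every real polynomial $H$ there is a constant $C$ with the following property. Let $\gamma(t)$, $t\in J$, be the ovals of a period annulus of $H$. If the principal Melnikov function of a perturbation \eqref{fol} has order $k$, and $\omega_1,\dots,\omega_k$ have degree at most $m$, $m\ge1$, then $M_k$ has at most $Ckm$ zeros on $J$, counted with multiplicities.
\end{theorem}

\begin{proof}
The polynomial $H$ has finitely many maximal period annuli, and $\Sigma$ cuts each of the corresponding intervals into finitely many parts. On each part, Theorem \ref{length}(i) gives
$$M_k=\prod_{c\in\Sigma}(t-c)^{-D_0}\cdot pX\mathbf c,$$
where $D_0$ and the degrees of the entries of $p$ are at most $Ckm$. The matrix $X$ does not depend on the perturbation. Its logarithmic derivative $X'X^{-1}$ is rational, and its local monodromies have roots of unity as eigenvalues.

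Apply Lemma \ref{end} near each singular endpoint, using the variable $1/t$ at infinity, and Lemma \ref{arc} on the remaining compact segment. The multiplicities at the points of $J\cap\Sigma$ are bounded by the last assertion of Lemma \ref{end}.
\end{proof}

For a real perturbation which is analytic in $\e$, the expansion \eqref{ret} and Hurwitz's theorem now give the following.

\begin{corollary}
For every compact subset of the period annulus and all sufficiently small $\e\ne0$, at most $Ckm$ limit cycles of \eqref{fol} lie in this subset.
\end{corollary}

\end{document}
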